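\documentclass[11pt,reqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\def\S{\mathbb S}
\def\cS{\mathcal S}
\def\bF{\mathbb F}
\def\n{\nabla}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Gap Theorems for Einstein Manifolds of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an asymptotically sharp gap theorem for the largest eigenvalue of the Weyl
tensor of Einstein manifolds with $Ric=g$, bounded $|W|$ and large dimension. As an
application we obtain a second gap theorem of Peng--Terng type, with a gap independent
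of the dimension. In particular, if $|W|^2$ is a constant not exceeding $2+\eps_0$, then
such a manifold is covered by a round sphere or by a product of two round spheres.
\end{abstract}

\section{Introduction}

Let $(M^n,g)$, $n\ge4$, be a closed connected Einstein manifold of positive scalar
curvature, scaled so that
\begin{equation}\label{1.1}
Ric=g .
\end{equation}
Its Weyl tensor $W$ satisfies the elliptic system
\begin{equation}\label{1.2}
\Delta W=2W-Q(W),
\end{equation}
where $Q(W)_{ijkl}=W_{ijpq}W_{klpq}+2W_{ipkq}W_{jplq}-2W_{iplq}W_{jpkq}$. We write
$|W|^2=\sum W_{ijkl}^2$.

Solutions of \eqref{1.1} are the simplest compact singularity models of the Ricci flow.
Spherical space forms, which have $W=0$, are isolated among them, and it is a classical
problem to find the Einstein metrics that come next.

In dimension four, M. Gursky and C. LeBrun \cite{GL} proved a sharp integral gap for the
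self-dual Weyl tensor. It implies $\max|W|^2\ge8/3$ unless $W=0$, and $\mathbb{CP}^2$
attains this value.

In higher dimensions, pointwise gaps follow from the work of S. Tachibana \cite{T} and
G. Huisken \cite{H}, and integral gaps were obtained by M. Singer \cite{Sg} and by
E. Hebey and M. Vaugon \cite{HV}. The Einstein products $\S^p\times\S^q$, $p+q=n$, have
\begin{equation}\label{1.3}
|W|^2=2+\frac2{p-1}+\frac2{q-1}-\frac2{n-1}.
\end{equation}
C. B\"ohm and B. Wilking conjectured that for $n\ge12$ the balanced product gives the
least nonzero value of $\max|W|$; see K. Poljsak \cite{P}, who studies the problem in
dimensions below $12$.

For minimal submanifolds of spheres the corresponding first gap goes back to J. Simons
\cite{Si}, and its sharp form in arbitrary codimension was recently obtained by J. Ge,
K. Jia and F. Li \cite{GJL}. For hypersurfaces one also knows a second gap. C. K. Peng and
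C. L. Terng \cite{PT1,PT2} found it in their work on Chern's problem, and Q. Ding and
Y. L. Xin \cite{DX} showed that, for $n\ge6$, the condition $n\le|A|^2\le n+n/23$
characterizes the Clifford products. We know of no intrinsic counterpart of these second
gap theorems in higher dimensions. One difficulty is that, by \eqref{1.3}, the number of
distinct values of $|W|^2$ in any fixed interval $(2,2+\eps)$ grows like $n/2$.

In this paper we settle the second gap problem in all large dimensions. The main step is
a gap theorem for the self-adjoint operator on $2$-tensors given by
\begin{equation}\label{1.4}
W(B)_{jl}=W_{ijkl}B_{ik}.
\end{equation}
On skew tensors this is the usual Weyl curvature operator. On symmetric tensors it is the
Weyl operator of the second kind.

\begin{theorem}\label{thm1}
For every $K>0$ and $0<\delta<1$ there is $n_0=n_0(K,\delta)$ with the following
property. If $M^n$ satisfies \eqref{1.1}, $n\ge n_0$, $|W|\le K$, and
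\begin{equation}\label{1.5}
\la W(B),B\ra\le(1-\delta)|B|^2\qquad\text{for all $2$-tensors }B,
\end{equation}
then $M$ is a spherical space form.
\end{theorem}

\begin{theorem}\label{thm2}
There are absolute constants $\eps_0>0$ and $n_1$ with the following property. If $M^n$
satisfies \eqref{1.1}, $n\ge n_1$, and everywhere
\begin{equation}\label{1.6}
\la Q(W),W\ra\ge2|W|^2,\qquad |W|^2\le2+\eps_0,
\end{equation}
then the universal cover of $M$ is one of the following:

\smallskip
(i) the round sphere $\S^n(\sqrt{n-1})$;

(ii) a product $\S^p(\sqrt{p-1})\times\S^q(\sqrt{q-1})$ with $p+q=n$.
\end{theorem}

The first inequality in \eqref{1.6} gives a sign to the algebraic term of the Bochner
formula, exactly as $|A|^2\ge n$ does in Simons' formula. By \eqref{2.6} below, it holds
whenever $|W|$ is constant. Thus we have:

\begin{corollary}
If $M^n$ satisfies \eqref{1.1}, $n\ge n_1$, and $|W|^2$ is a constant not exceeding
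$2+\eps_0$, then $|W|^2$ is zero or one of the numbers \eqref{1.3}, and the universal
cover of $M$ is as in (i) or (ii). In particular this applies to homogeneous Einstein
metrics.
\end{corollary}

\begin{remark}
The threshold $1$ in \eqref{1.5} is optimal on symmetric tensors and on skew tensors
separately. Neither the bound on $|W|$ nor the restriction on $n$ can be dropped from
Theorem \ref{thm1}. See Section 6.
\end{remark}

\begin{remark}
Our constants $n_0$ and $n_1$ are very large, and we obtain nothing in small dimensions.
We also do not know whether the first inequality in \eqref{1.6} can be omitted.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm1} uses the equation for a partial trace of $W$, in which
the troublesome part of $Q$ becomes an error term. Passing to a trace in this way is a
known device; H.-D. Cao and H. Li \cite{CL} use it for the mean curvature of
self-shrinkers of higher codimension. The main work here is to produce a large subspace
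over which the trace can be taken. The last step is an approximate form of the principle
that a large nullity space forces constant curvature, cf.\ D. Ferus \cite{F}.
\end{remark}

\section{Preliminaries}

We use orthonormal frames and sum over repeated indices. Put $\kappa=1/(n-1)$ and
$(h\wedge h)_{ijkl}=h_{ik}h_{jl}-h_{il}h_{jk}$. The curvature tensor satisfies
\begin{equation}\label{2.1}
R=W+\kappa\,g\wedge g,\qquad |R|^2=|W|^2+\frac{2n}{n-1}.
\end{equation}
The Ricci identity reads $[\n_a,\n_b]X_c=R_{abcq}X_q=:(\Omega_{ab}X)_c$. Equation
\eqref{1.2} follows from $\Delta R=2R-Q(R)$ (see \cite{Br}) and
$Q(R)=Q(W)+2\kappa\,g\wedge g$ (see \cite{BW}). The second Bianchi identity gives
$\n_p\Omega_{pa}=0$, $\n_iW_{ijkl}=0$ and
\begin{equation}\label{2.2}
\n_aW_{ijkl}=\n_iW_{ajkl}-\n_jW_{aikl}=\n_kW_{ijal}-\n_lW_{ijak}.
\end{equation}
Hence, for every tensor $\Phi$,
\begin{equation}\label{2.3}
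\Delta\n_a\Phi=\n_a\Delta\Phi+\n_a\Phi+2\Omega_{pa}\n_p\Phi ,
\end{equation}
where $\Omega_{pa}$ acts on each index of $\Phi$.

Any algebraic curvature tensor $W$ acts on $2$-tensors by \eqref{1.4}. For skew $B$ we
have $W(B)_{jl}=\frac12W_{ikjl}B_{ik}$. The square of this operator is the tensor
$X_{ijkl}=W_{ipkq}W_{jplq}$, and the first Bianchi identity gives
\begin{equation}\label{2.4}
Q(W)_{ijkl}=2(X_{ijkl}-X_{ijlk}+X_{ikjl}-X_{iljk}).
\end{equation}
It follows that $\la Q(W),Z\ra=q(W,W,Z)$ for all algebraic curvature tensors $Z$, where
$q$ is the symmetric trilinear form
\begin{equation}\label{2.5}
q(Z_1,Z_2,Z_3)=4\tr_{\rm Sym^2}(Z_1Z_2Z_3)+12\tr_{\Lambda^2}(Z_1Z_2Z_3).
\end{equation}
From \eqref{1.2} we get
\begin{equation}\label{2.6}
\tfrac12\Delta|W|^2=|\n W|^2+2|W|^2-\la Q(W),W\ra .
\end{equation}
Since $|Q(W)|\le5|W|^2$, the maximum principle shows that
\begin{equation}\label{2.7}
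\max|W|<2/5\quad\Longrightarrow\quad W\equiv0.
\end{equation}

From now until the end of Section 4 we assume $|W|\le K$ and \eqref{1.5}. The letters
$C,c$ denote positive constants that depend on $K$, $\delta$ and the number of
derivatives involved, but {\it not on $n$ or $M$}. We write $u\preceq v$ for $u\le Cv^c$.
For a matrix, $\|\cdot\|$ is the operator norm and $\|\cdot\|_1$ is the trace norm.

We call $\Phi$ {\it controlled} if $|\n^m\Phi|\le C$ for each $m$. A contraction of two
tensors, in which every summed pair has one index on each factor, has norm at most the
product of the norms. Such contractions therefore preserve controlled tensors.

We regard tensors as vector-valued functions on the orthonormal frame bundle of $M$, on
which $\n$ and $\Delta$ become the horizontal gradient and Laplacian. The weak maximum
principle holds there, and tensors can be contracted with constant matrices.

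\begin{lemma}\label{lem21}
The tensors $W$ and $R$ are controlled. If $Z$ is controlled, $1\le\lambda\le C$, and
$\lambda\Phi-\Delta\Phi=Z$, then $\Phi$ is controlled. In both cases the Laplacians of
all covariant derivatives are bounded as well.
\end{lemma}

\begin{proof}
This is the Bernstein argument, as in \cite{Sh}. Let $\Phi_m$ be $\n^mW$ or $\n^m\Phi$.
Both $\Phi_0$ and $\Delta\Phi_0$ are bounded, using the maximum principle in the second
case. Suppose that $\Phi_j$ and $\Delta\Phi_j$ are bounded for $j<m$. By \eqref{2.1} and
\eqref{2.3}, $|\Delta\Phi_m|\le C(1+|\Phi_m|)$. For a large constant $A$ we then have
\[
\Delta(|\Phi_m|^2+A|\Phi_{m-1}|^2)\ge|\Phi_m|^2-C ,
\]
and the maximum principle bounds $\Phi_m$.
\end{proof}

Set $\Lambda=2K^2+8$, so that $\Lambda>2|R|^2$, and let $\cS=(\Lambda-\Delta)^{-1}$. This
operator is defined on tensors. It is therefore defined on all functions on the frame
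bundle that are polynomials in components of tensors, and we apply it only to such
functions. It commutes with $\Delta$ and preserves inequalities.

\begin{lemma}\label{lem22}
(i) If $\Phi$ is vector-valued and $|\Phi|+|\Delta\Phi|\le C$, then
\[
|\Phi|^2+\cS|\n\Phi|^2\le C(\cS|\Phi|^2)^{1/2}.
\]
(ii) If $0\le v\le C$, $c\le\beta\le\Lambda$ and $\Delta u\ge\beta u-C\cS v$, then
$u\preceq\cS v$. In particular $\cS\cS v\preceq\cS v$.
\end{lemma}

\begin{proof}
(i) For every $s>0$,
\[
(\Lambda-\Delta)|\Phi|^2+2|\n\Phi|^2\le C|\Phi|\le C(s+|\Phi|^2/s).
\]
Apply $\cS$ and optimize $s$ at each point.

(ii) Let $z=\cS v+s$ with $0<s<1$, and let $\alpha=\beta/(2\Lambda)$. From
$\Delta z\le\Lambda z$ we get $\Delta z^\alpha\le\frac\beta2z^\alpha$. Also
$z\le Cz^\alpha$. Hence $\Delta(u-Az^\alpha)\ge\beta(u-Az^\alpha)$ for a large constant
$A$ independent of $s$. So $u\le Az^\alpha$, and we let $s\to0$.
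\end{proof}

\section{A Key Lemma}

Define the nonnegative symmetric tensors
\[
T_{ij}=W_{ipqr}W_{jpqr},\qquad F=\cS T.
\]
They are controlled, and $\tr F\le C$. In this section we show that almost all of
$\tr F$ is carried by a bounded number of directions.

For a constant matrix $B$ with $\|B\|\le1$, put
\[
(V_m)_{a_1\cdots a_mjl}=B_{ik}\n_{a_1}\cdots\n_{a_m}W_{ijkl},\qquad
(BW)_{kjpq}=B_{ik}W_{ijpq}.
\]
Note that $V_0=W(B)$, $\n V_m=V_{m+1}$ and $|BW|\le K$.

\begin{lemma}\label{lem31}
We have
\begin{equation}\label{3.1}
\Delta|V_0|^2\ge2\delta|V_0|^2-C|BW|^2,
\end{equation}
and $|V_m|+|\Delta V_m|\le C$ for each $m$.
\end{lemma}

\begin{proof}
Contracting \eqref{1.2} with $B$ gives
\[
(\Delta V_0)_{jl}=2(V_0)_{jl}-2W(V_0)_{jl}-B_{ik}(W_{ijpq}W_{klpq}-2W_{iplq}W_{jpkq}).
\]
The last term has norm at most $3K|BW|$. So \eqref{1.5} implies \eqref{3.1}, and
therefore $V_0$ and $\Delta V_0$ are bounded.

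By \eqref{1.2} and \eqref{2.3}, $\Delta\n^mW_{ijkl}-(m+2)\n^mW_{ijkl}$ is a sum of a
bounded number of contractions of two controlled tensors. If $i$ and $k$ lie on different
factors, the contraction of the term with $B$ is bounded, because $\|B\|\le1$. If they lie
on the same factor, they occupy the first and third places of $W$, and the contraction of
that factor with $B$ is some $V_r$ with $r\le m$. Hence
$|\Delta V_m|\le C(1+\sum_{r\le m}|V_r|)$, and the argument of Lemma \ref{lem21} applies.
\end{proof}

\begin{lemma}\label{lem32}
At every point, the eigenvalues $\tau_i$ of $T$ satisfy
\[
\sum_i\min(\tau_i,s)\le Cs^{1/4}\qquad\text{for all }s>0.
\]
\end{lemma}

\begin{proof}
View $4$-tensors as $n\times n^3$ matrices, with the first index as row index. Then
$T=WW^*$. Let $\Psi$ be the maximum of $2\la W,U\ra-|U|^2$ over the frame bundle and over
all constant arrays $U$ with $\|U\|\le\sqrt s$. Choosing $U$ with the singular vectors of
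$W$ and singular values $\min(\sqrt{\tau_i},\sqrt s)$, we see that
$\sum\min(\tau_i,s)\le\Psi$ everywhere. At the maximum we have $|U|\le2K$ and
$\la\Delta W,U\ra\le0$. Thus
\[
\Psi\le2\la W,U\ra\le\la Q(W),U\ra .
\]
Permuting the last three indices of $U$ changes neither $|U|$ nor $\|U\|$. By
\eqref{2.4}, it therefore suffices to estimate $|\la X,U\ra|$.

Let $B^\alpha$ be an orthonormal eigenbasis of the operator \eqref{1.4}, with eigenvalues
$\mu_\alpha$. Then $\sum\mu_\alpha^2\le K^2$ and
$X_{ijkl}=\sum\mu_\alpha^2B^\alpha_{ik}B^\alpha_{jl}$. By Lemma \ref{lem31},
\[
|\mu_\alpha|\,\|B^\alpha\|_1=\max_{\|B\|\le1}\la B^\alpha,W(B)\ra\le C .
\]
The singular value decomposition of $B^\alpha$ shows that
$|B^\alpha_{ik}B^\alpha_{jl}U_{ijkl}|\le\|B^\alpha\|_1\|U\|$. So the terms with
$|\mu_\alpha|>s^{1/4}$ contribute at most
\[
C\sqrt s\sum_{|\mu_\alpha|>s^{1/4}}|\mu_\alpha|\le Cs^{1/4}.
\]
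The remaining terms of $X$ add up to a tensor of norm at most $Ks^{1/4}$.
\end{proof}

To carry this information from $T$ to $F$ we need two gradient estimates.

\begin{lemma}\label{lem33}
Let $e_i$ be an orthonormal eigenbasis of $F$ at a point, with eigenvalues $f_i$. Then
\begin{equation}\label{3.2}
\sum_{f_i+f_j>0}\frac{|\n F_{ij}|^2}{f_i+f_j}\le C,
\end{equation}
and, for each fixed $i$ and each $s>0$,
\begin{equation}\label{3.3}
\sum_{j:\ f_j\le s}|\n F_{ij}|^2\le Cs^c .
\end{equation}
\end{lemma}

\begin{proof}
{\it Proof of \eqref{3.2}.} The argument is an elliptic version of the derivative
formulas for heat semigroups on vector bundles, cf.\ \cite{DT}. We continue to view $W$
as an $n\times n^3$ matrix. Define matrix-valued tensors $G_a$ and $H_{ab}$ by
\begin{align*}
(\Lambda+1-\Delta)G_a&=\n_aW\,W^*+2\Omega_{ap}\n_pF,\\
(\Lambda+2-\Delta)H_{ab}&=\n_aW\,\n_bW^*+2\Omega_{ap}\n_pG_b^*
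+2\n_pG_a\,\Omega_{bp}^*+2\Omega_{ap}F\Omega_{bp}^* ,
\end{align*}
where the products are matrix products. By \eqref{2.3}, $\n_aF$ and $G_a+G_a^*$ satisfy
the same equation, so they are equal. By Lemma \ref{lem21}, $G$ is controlled. Tracing the
second equation and using the maximum principle, we get $\sum_a\tr H_{aa}\le C$.

We claim that
\[
\bF=\begin{pmatrix}F&G^*\\G&H\end{pmatrix}\ge0
\qquad\text{on }\ \mathcal V=TM\oplus(T^*M\otimes TM).
\]
Let $N$ be the projection onto the second summand. Consider the connection
$\tilde\n=\n+\Gamma$ on $\mathcal V$, where $\Gamma_p(Y,(Y_a))=(0,(\Omega_{ap}Y)_a)$.
Since $\Gamma_p\Gamma_q=0$ and $\n_p\Gamma_p=0$, its Laplacian on
${\rm Sym}^2\mathcal V$ is
\[
\tilde\Delta\bF=\Delta\bF+2\Gamma_p\n_p\bF+2\n_p\bF\,\Gamma_p^*+2\Gamma_p\bF\Gamma_p^* .
\]
The equations for $F$, $G$ and $H$ say that $\Lambda\bF+N\bF+\bF N-\tilde\Delta\bF$ is
the Gram matrix of $(W,\n W)$, which is nonnegative. Suppose that the least eigenvalue of
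$\bF$ over $M$ is $-\nu<0$, attained at a point $x$ and a unit vector $\xi$. Extend $\xi$
along the geodesics from $x$, parallel for the connection dual to $\tilde\n$. The function
$(\bF+\nu I)(\xi,\xi)$ is nonnegative and vanishes at $x$. Hence, at $x$,
\[
0\le\tilde\Delta\bF(\xi,\xi)+2\nu\sum_p|\Gamma_p^*\xi|^2\le(2|R|^2-\Lambda)\nu<0 .
\]
This contradiction proves the claim.

Taking a Schur complement, we find $\sum(G_a)_{ij}^2/f_j\le\sum\tr H_{aa}\le C$, with
$(G_a)_{ij}=0$ when $f_j=0$. Since $\n_aF_{ij}=(G_a)_{ij}+(G_a)_{ji}$, the Cauchy--Schwarz
inequality gives \eqref{3.2}.

\smallskip
{\it Proof of \eqref{3.3}.} For $\|B\|\le1$ let $Y(B)_j=B_{ab}\n_aF_{bj}$, and let $y$ be
the maximum of $|Y(B)|$ over all frames and all such $B$. By \eqref{2.3},
\[
(\Lambda+1-\Delta)Y(B)_j
=B_{ab}\n_aT_{bj}+2B_{ab}R_{apbq}\n_pF_{qj}-2B_{ab}R_{pajq}\n_pF_{bq}.
\]
The last term is bounded. So is the first, which equals
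\[
B_{ab}\n_aW_{bpqr}W_{jpqr}+B_{ab}W_{bpqr}\n_aW_{jpqr};
\]
here $B_{ab}\n_aW_{bpqr}$ is bounded by \eqref{2.2} and Lemma \ref{lem31}. For the middle
term we use
\[
B_{ab}R_{apbq}=W(B)_{pq}+\kappa\big((\tr B)\delta_{pq}-B_{qp}\big).
\]
It shows that this term has norm at most $C+2\kappa(n+1)y\le C+4y$. The maximum principle
now gives $y\le C$. By duality, for fixed $i$ the matrix $Z_{ab}=\n_aF_{bi}$ satisfies
$\|Z\|_1\le C$.

Next let $w$ be a constant unit vector and $\Phi=F(w,\cdot)$. Then $|\Phi|^2\le CF(w,w)$
and $F(w,w)=\cS(T(w,w))$. So Lemma \ref{lem22}(ii) gives $\cS|\Phi|^2\preceq F(w,w)$.
Applying Lemma \ref{lem22}(i) first to $\Phi$ and then to $\n\Phi$, we obtain
$|\n F(w,\cdot)|\preceq F(w,w)$. If $\Pi$ is the projection onto the span of the $e_j$
with $f_j\le s$, this gives $\|Z\Pi\|\le Cs^c$. Therefore
$|Z\Pi|^2\le\|Z\Pi\|\,\|Z\|_1\le Cs^c$, which is \eqref{3.3}.
\end{proof}

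We can now prove the key lemma.

\begin{lemma}\label{key}
For every $\eta>0$ there is an integer $k=k(K,\delta,\eta)$ such that at each point of $M$
there is an orthogonal projection $\Pi$ of the tangent space with
\[
\tr\Pi\ge n-k,\qquad \tr(\Pi F)\le\eta .
\]
\end{lemma}

\begin{proof}
Fix an integer $L\ge2$. With $c$ as in \eqref{3.3}, choose $s_1=L^{-8}$ and positive
numbers $s_2,\dots,s_L$, independent of $n$, such that
\[
s_{l+1}\le s_l/4,\qquad s_{l+1}^c\le s_l^2/L^2 .
\]
Let $\chi_0$ be a smooth nonincreasing function with $\chi_0=1$ on $(-\infty,\frac12]$,
$\chi_0=0$ on $[1,\infty)$ and $|\chi_0'|\le3$. Put
\[
\chi_l(s)=\chi_0(s/s_l),\qquad \chi=\frac1L\sum_{l=1}^L\chi_l,\qquad
\phi(s)=\int_0^s\chi .
\]
Then $s|\chi'(s)|\le3/L$, and so $\phi(s)\le s\chi(s)+3s/L$ for $s\ge0$.

The function $\sigma=\tr\phi(F)$ is smooth. The usual formula for the second derivative
of a trace function (see \cite[Chapter V]{Bh}) gives
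\[
\Delta\sigma=\tr(\chi(F)\Delta F)+\sum_{i,j}\chi[f_i,f_j]\,|\n F_{ij}|^2 ,
\]
where $\chi[\cdot,\cdot]$ is the first divided difference. Since $\Delta F=\Lambda F-T$,
at a maximum point of $\sigma$ we have
\begin{equation}\label{3.4}
\Lambda\tr(\chi(F)F)\le\tr(\chi(F)T)+\sum_{i,j}\big|\chi[f_i,f_j]\big|\,|\n F_{ij}|^2 .
\end{equation}

Lemma \ref{lem22}(i), applied to $W(w,\cdot,\cdot,\cdot)$, gives
$T(w,w)\le CF(w,w)^{1/2}$ for unit vectors $w$. So the compression of $T$ to the span of
the $e_j$ with $f_j\le s_1$ has eigenvalues at most $Cs_1^{1/2}$. By interlacing and
Lemma \ref{lem32},
\[
\tr(\chi(F)T)\le\sum_i\min(\tau_i,Cs_1^{1/2})\le Cs_1^{1/8}=C/L .
\]

For the last sum in \eqref{3.4} it suffices to consider $f_j\le f_i$. The number
$\chi_l[f_i,f_j]$ vanishes unless $f_j<s_l$ and $f_i>s_l/2$. In that case its absolute
value is at most $9/(f_i+f_j)$, as one sees by treating $f_i\le2s_l$ and $f_i>2s_l$
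separately. By \eqref{3.2}, the pairs for which at most one of these $L$ numbers is
nonzero contribute at most $C/L$. For any other pair there is $l<L$ with $f_i>s_l/2$ and
$f_j<s_{l+1}$, and then $|\chi[f_i,f_j]|\le18/s_l$. At most $C/s_l$ eigenvalues exceed
$s_l/2$. So by \eqref{3.3} these pairs contribute at most
\[
C\sum_{l<L}s_l^{-2}s_{l+1}^c\le C/L .
\]

Thus $\tr(\chi(F)F)\le C/L$ at the maximum point, and hence $\sigma\le C/L$ on all of $M$.
At any point, let $\Pi$ be the projection onto the span of the $e_j$ with $f_j\le s_L/2$.
Then $\tr(\Pi F)\le\sigma\le C/L$ and $\tr\Pi\ge n-C/s_L$. It remains to take $L$ large.
\end{proof}

\section{Proof of Theorem 1.1}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $x$ be a maximum point of $|W|$. Given $0<\eta<1$, take $\Pi$ at $x$ from Lemma
\ref{key}. Fix a frame at $x$, regard $\Pi$ as a constant matrix, and form $V_m$ with
$B=\Pi$.

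We have $\cS|\Pi W|^2=\tr(\Pi F)$. Applying $\cS$ to \eqref{3.1} and using Lemma
\ref{lem22}(ii), we get $\cS|V_0|^2\preceq\tr(\Pi F)$. By Lemma \ref{lem31}, we may apply
Lemma \ref{lem22}(i) successively to $V_0$, $V_1$ and $V_2$. It also applies to $\Pi W$.
Hence, at the chosen frame,
\begin{equation}\label{4.1}
|\Pi W|+|V_0|+|V_2|\le C\eta^c .
\end{equation}

The Hessian of $|W|^2$ is nonpositive at $x$. Together with \eqref{2.2}, this gives
\begin{equation}\label{4.2}
0\ge\Pi_{ab}\la\n_a\n_bW,W\ra=2\,\Pi_{ab}\n_a\n_iW_{bjkl}\,W_{ijkl}.
\end{equation}
By the Ricci identity,
\[
\n_a\n_iW_{bjkl}=\n_i\n_aW_{bjkl}+R_{aibq}W_{qjkl}
+R_{aijq}W_{bqkl}+R_{aikq}W_{bjql}+R_{ailq}W_{bjkq}.
\]
We contract the right side with $\Pi_{ab}$. By \eqref{2.2}, the first term becomes
$(V_2)_{ikjl}-(V_2)_{iljk}$. Each of the last three has norm at most $|R|\,|\Pi W|$. For
the second we have
\[
\Pi_{ab}R_{aibq}=(V_0)_{iq}+\kappa\big((\tr\Pi)\delta_{iq}-\Pi_{iq}\big).
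\]
So \eqref{4.1} and \eqref{4.2} imply
\[
\kappa(\tr\Pi)\,|W(x)|\le C\eta^c .
\]
Choose $\eta=\eta(K,\delta)$ so that the right side is less than $1/5$. If
$n\ge2k(K,\delta,\eta)$, then $\kappa\tr\Pi\ge1/2$, and so $\max|W|<2/5$. By \eqref{2.7},
$W\equiv0$.
\end{proof}

\section{Proof of Theorem 1.2}

In this section all constants are absolute. At each point let $\mu$ be the largest
eigenvalue of $W$ on symmetric tensors, and let $h$ be a corresponding eigentensor with
$|h|=1$. Put
\[
W_0=h\wedge h,\qquad E=W-W_0,\qquad t=\tr h^4,\qquad e=|W|^2-2 .
\]
Since $|W_0|^2=2-2t$ and $\la W,W_0\ra=2\mu$, we have
\begin{equation}\label{5.1}
d^2:=|E|^2+2t=e+4(1-\mu).
\end{equation}
Thus $d\ge0$ is a continuous function on $M$, independent of the choice of $h$. Note that
$\|h\|^2\le\sqrt t\le d$, and that $|e|\le Cd$ when $d\le1$. Moreover
$W_0(B)=\la h,B\ra h-hB^*h$. Hence both $W_0$ and $W$ differ from the projection
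$h\otimes h$ by at most $2d$ in operator norm.

\begin{lemma}\label{lem51}
At points where $d\le1$,
\[
\la Q(W),W\ra-2|W|^2\le e-d^2+C(d^{5/2}+e^2).
\]
\end{lemma}

\begin{proof}
Diagonalize $h$, with eigenvalues $h_i$. A direct computation gives $Q(W_0)=2W_0+Z$. Up to
the curvature symmetries, the only nonzero components of $Z$ are
\[
Z_{ijij}=2h_ih_j(h_ih_j-h_i^2-h_j^2),\qquad i\ne j\quad\text{(no summation)}.
\]
Since $\tr h^6\le t^{3/2}$ and $(\tr h^3)^2\le t$, we get $|Z|\le Ct^{3/4}$ and
\[
\la Z,W_0\ra=4(\tr h^3)^2-8t+4\tr h^6\le-4t+4t^{3/2}.
\]
Next, $E(h)=(\mu-1)h+h^3$, so $|E(h)|^2\le C(e^2+d^3)$ by \eqref{5.1}. From \eqref{2.5} we
obtain
\[
q(W_0,E,E)\le4|E(h)|^2+Cd|E|^2\le C(e^2+d^3),\qquad q(E,E,E)\le Cd^3 .
\]
Expanding $q(W,W,W)$ and $|W|^2$ about $W_0$, we find
\[
\la Q(W),W\ra-2|W|^2\le-4t+2\la W_0,E\ra-2|E|^2+C(d^{5/2}+e^2).
\]
The lemma follows because $2\la W_0,E\ra=e+2t-|E|^2$.
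\end{proof}

\begin{lemma}\label{lem52}
At points where $d\le1$,
\[
\tfrac12\Delta|\n W|^2\ge\big(1-C(d+\kappa)\big)|\n W|^2-C|\n e|^2 .
\]
\end{lemma}

\begin{proof}
Write $\Phi=\n W$. By \eqref{1.2} and \eqref{2.3},
\[
\tfrac12\Delta|\Phi|^2=|\n\Phi|^2+3|\Phi|^2-2q(W,\n_aW,\n_aW)
-8R_{paqi}\n_pW_{qjkl}\n_aW_{ijkl}.
\]
As an operator on $2$-tensors, $R$ differs from $h\otimes h+\kappa\,g\otimes g$ by at most
$2d+\kappa$. The part $g\otimes g$ contributes nothing to the last term, since $W$ is
divergence free. Put $Y_{ajl}=h_{ik}\n_aW_{ijkl}$ and $Y'_{jkl}=h_{ai}\n_aW_{ijkl}$. Using
\eqref{2.5}, we get
\begin{equation}\label{5.2}
\tfrac12\Delta|\Phi|^2\ge3|\Phi|^2-8|Y|^2-8|Y'|^2-C(d+\kappa)|\Phi|^2 .
\end{equation}

For each of the ten pairs $\pi$ of positions in a $5$-tensor, let $c_\pi$ be contraction
with $h$ in those positions. Then $P_\pi=c_\pi^*c_\pi$ is an orthogonal projection. The
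symmetries of $W$ give
\[
J:=\sum_\pi\la P_\pi\Phi,\Phi\ra=4|Y|^2+4|Y'|^2 .
\]
If $\pi$ and $\pi'$ share exactly one position, then $\|P_\pi P_{\pi'}\|\le\|h\|^2\le d$.
If they are disjoint, then $\la P_\pi\Phi,P_{\pi'}\Phi\ra=|c_\pi c_{\pi'}\Phi|^2$. Up to
sign, the vector $c_\pi c_{\pi'}\Phi$ is zero or one of
\[
\xi_a=h_{ik}h_{jl}\n_aW_{ijkl},\qquad \zeta_k=h_{ai}h_{jl}\n_aW_{ijkl}.
\]
By \eqref{2.2}, $\xi=2\zeta$. Furthermore
\[
2\xi_a=\la\n_aW,W_0\ra=\tfrac12\n_ae-\la\n_aW,E\ra .
\]
Therefore
\[
J^2\le|\Phi|^2\Big|\sum_\pi P_\pi\Phi\Big|^2\le|\Phi|^2\big(J+Cd|\Phi|^2+C|\n e|^2\big).
\]
This implies $J\le(1+Cd)|\Phi|^2+C|\n e|^2$, and we substitute into \eqref{5.2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Assume $W\not\equiv0$. We take $\eps_0<1/10$ and $n_1\ge n_0(\sqrt3,\eps_0)$. By Theorem
\ref{thm1}, at some point $W$ has an eigenvalue greater than $1-\eps_0$. On skew tensors
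the eigenvalues are at most $|W|/2<1-\eps_0$. So $\mu>1-\eps_0$ at that point, and there
$d^2\le5\eps_0$ by \eqref{5.1}.

By Lemma \ref{lem51} and \eqref{1.6}, there is an absolute constant $0<d_0\le1$ such that
$d\le d_0$ implies $d^2/2\le e+|e|/2$, and hence
\begin{equation}\label{5.3}
0\le e\le\eps_0,\qquad d^2\le3\eps_0 .
\end{equation}
Take $5\eps_0<d_0^2$. The set $\{d\le d_0\}$ is then nonempty, closed and open, so
\eqref{5.3} holds on all of $M$.

Let $v=\la Q(W),W\ra-2|W|^2\ge0$. By \eqref{2.6}, $\frac12\Delta e=|\n W|^2-v$. In
particular $\int_Mv=\int_M|\n W|^2$. As in \cite{PT2}, we multiply by $e$ and integrate to
get
\[
\int_M|\n e|^2=2\int_Me\,(v-|\n W|^2)\le2\eps_0\int_M|\n W|^2 .
\]
Integrating the inequality of Lemma \ref{lem52} now gives
\[
0\ge\big(1-C(\sqrt{\eps_0}+\kappa)\big)\int_M|\n W|^2 .
\]
We fix $\eps_0$ small and then $n_1$ large, and conclude that $\n W=0$.

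The eigenvalues of $W$ are now constant. Since $W$ is within $2d$ of $h\otimes h$, the
eigenvalue $\mu$ is simple and positive. So $h$ can be chosen parallel on the universal
cover $\tilde M$. It is trace free, because $W(g)=0$. By de Rham's theorem,
$\tilde M=M_1^p\times M_2^q$. Both factors satisfy $Ric=g$, so $p,q\ge2$. Let $W_1$ and
$W_2$ be their Weyl tensors, taken to be zero in dimensions two and three. By \eqref{2.1},
\[
|W|^2=|W_1|^2+|W_2|^2+2+\frac2{p-1}+\frac2{q-1}-\frac2{n-1}.
\]
Hence $|W_1|^2+|W_2|^2<\eps_0<4/25$. By \eqref{2.7}, both factors are round spheres.
\end{proof}

\section{Further Remarks}

We close with examples showing the role of each hypothesis. All metrics satisfy $Ric=g$.

\begin{example}
On $\S^m\times\S^m$ we have $|W|^2\to2$ as $m\to\infty$. The parallel trace-free symmetric
tensor is an eigentensor of $W$ with eigenvalue $1+\kappa$, while the eigenvalues on skew
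tensors tend to zero. On $\mathbb{CP}^m$ we have $|W|^2\to6$. The K\"ahler form has
eigenvalue $1-\kappa$, while the eigenvalues on symmetric tensors tend to zero. So the
threshold in Theorem \ref{thm1} cannot be raised on either kind of tensor.
\end{example}

\begin{example}
On $SU(m)$, $m\ge3$, with a bi-invariant metric, all eigenvalues of $W$ are at most
$\frac12+\kappa$, and $|R|^2=n$. So a bound on $|W|$ is necessary in Theorem \ref{thm1}.
\end{example}

\begin{example}
On $\mathbb{CP}^2$ the largest eigenvalue of $W$ is $2/3$, so Theorem \ref{thm1} fails in
small dimensions. Extended by zero to $\mathbb R^n$, this tensor is an algebraic Weyl
tensor with $Q(W)=2W$ and $|W|^2=8/3$, and it satisfies \eqref{1.5} with $\delta=1/3$ for
every $n$. Thus Theorem \ref{thm1} cannot be deduced from \eqref{2.6} and a pointwise
estimate of the cubic term.
\end{example}

\begin{example}
On $\S^m\times\S^m\times\S^m$ the norm of $W$ is constant and $|W|^2\to4$. So the constant
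$\eps_0$ in Theorem \ref{thm2} cannot exceed $2$. It would be interesting to know whether
every $\eps_0<2$ is admissible.
\end{example}

\begin{thebibliography}{99}
\bibitem{Bh} R. Bhatia, {\it Matrix Analysis}, Springer, 1997.

\bibitem{BW} C. B\"ohm and B. Wilking, Manifolds with positive curvature operators are
space forms, Ann. of Math. 167 (2008), 1079--1097.

\bibitem{Br} S. Brendle, Einstein manifolds with nonnegative isotropic curvature are
locally symmetric, Duke Math. J. 151 (2010), 1--21.

\bibitem{CL} H.-D. Cao and H. Li, A gap theorem for self-shrinkers of the mean curvature
flow in arbitrary codimension, Calc. Var. Partial Differential Equations 46 (2013),
879--889.

\bibitem{DX} Q. Ding and Y. L. Xin, On Chern's problem for rigidity of minimal
hypersurfaces in the spheres, Adv. Math. 227 (2011), 131--145.

\bibitem{DT} B. Driver and A. Thalmaier, Heat equation derivative formulas for vector
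bundles, J. Funct. Anal. 183 (2001), 42--108.

\bibitem{F} D. Ferus, Totally geodesic foliations, Math. Ann. 188 (1970), 313--316.

\bibitem{GJL} J. Ge, K. Jia and F. Li, The sharp first gap for minimal submanifolds in
spheres, arXiv:2611.08126.

\bibitem{GL} M. Gursky and C. LeBrun, On Einstein manifolds of non-negative sectional
curvature, Ann. Global Anal. Geom. 17 (1999), 315--328.

\bibitem{HV} E. Hebey and M. Vaugon, Effective $L_p$ pinching for the concircular
curvature, J. Geom. Anal. 6 (1996), 531--553.

\bibitem{H} G. Huisken, Ricci deformation of the metric on a Riemannian manifold,
J. Differential Geom. 21 (1985), 47--62.

\bibitem{PT1} C. K. Peng and C. L. Terng, Minimal hypersurfaces of spheres with constant
scalar curvature, Ann. of Math. Stud. 103, Princeton Univ. Press, 1983, 177--198.

\bibitem{PT2} C. K. Peng and C. L. Terng, The scalar curvature of minimal hypersurfaces in
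spheres, Math. Ann. 266 (1983), 105--113.

\bibitem{P} K. Poljsak, {\it Towards finding the second best Einstein metric in low
dimensions}, Ph.D. thesis, University of M\"unster.

\bibitem{Sh} W.-X. Shi, Deforming the metric on complete Riemannian manifolds,
J. Differential Geom. 30 (1989), 223--301.

\bibitem{Si} J. Simons, Minimal varieties in Riemannian manifolds, Ann. of Math. 88
(1968), 62--105.

\bibitem{Sg} M. Singer, Positive Einstein metrics with small $L^{n/2}$-norm of the Weyl
tensor, Differential Geom. Appl. 2 (1992), 269--274.

\bibitem{T} S. Tachibana, A theorem on Riemannian manifolds of positive curvature
operator, Proc. Japan Acad. 50 (1974), 301--302.
\end{thebibliography}

\end{document}
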